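\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\theoremstyle{remark}
\newtheorem*{convention}{Conventions}
\newtheorem*{MSC}{Mathematics subject classification (2020)}

\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Diff}{\mathrm{Diff}_\partial}

\title[Einstein metrics on the four-ball.]{The Dirichlet problem for Einstein metrics on the four-ball.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we study Einstein metrics on the four-ball which induce a given metric of positive scalar curvature on the boundary. We prove existence whenever the isometry group of the boundary metric has dimension at least two, for every Einstein constant below half the minimum of its scalar curvature. In particular, every torus invariant metric of positive scalar curvature on $S^3$ bounds a Ricci flat ball.

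Without symmetry, we obtain interior curvature estimates and a compactness theorem, which reduce existence to an upper bound on the mean curvature. We establish this bound only in the symmetric case.

\begin{MSC}
Primary: 53C25; Secondary: 58J32, 35B45
\end{MSC}
\end{abstract}

\section{Introduction.}
Let $M$ be a compact manifold with boundary, $\gamma$ a Riemannian metric on $\partial M$ and $\lambda\in\mathbb R$. The Dirichlet problem for the Einstein equation asks for a metric $g$ on $M$ with
\begin{equation}\label{DP}
\Ric(g)=\lambda g,\qquad g^T=\gamma,
\end{equation}
where $g^T$ is the metric induced on $\partial M$. When $M$ is a three-ball and $\lambda=0$ this is Weyl's problem, solved by Nirenberg in \cite{Ni} and Pogorelov in \cite{Po}.

\begin{theorem}
Every smooth metric of positive Gauss curvature on $S^2$ is induced on the boundary of a convex body in $\mathbb R^3$.
\end{theorem}

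In dimension four, solutions of (\ref{DP}) are the classical solutions of Euclidean gravity in a cavity. Here the Einstein equation no longer determines the curvature, and much less is known.

On the local theory, Anderson in \cite{An08} shows that (\ref{DP}) is not an elliptic boundary value problem, whereas prescribing the conformal class and the mean curvature of the boundary is. An and Huang in \cite{AH} study the latter problem near generic solutions. Witten in \cite{Wi} points out that the Dirichlet condition should behave well when $H\gamma-A$ is definite, where $A$ is the second fundamental form and $H$ its trace.

The global results we are aware of concern homogeneous boundary metrics, for which (\ref{DP}) reduces to ordinary differential equations. Akbar and Gibbons in \cite{AG} and Akbar and D'Eath in \cite{AD} fill Berger spheres with explicit metrics, and Buttsworth in \cite{Bu} treats cohomogeneity one manifolds with two boundary components. More is known when there is no finite boundary. See \cite{AnPE,CG,Lo,MWYZ} for compactness of Poincar\'e--Einstein metrics in dimension four, \cite{BC} for a degree theory of expanding Ricci solitons, and \cite{KL,LS,CD} for complete Einstein metrics with torus symmetry.

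Our main result solves (\ref{DP}) on the four-ball for an infinite dimensional class of data, with no smallness assumption. We write $R_\gamma$ for the scalar curvature of $\gamma$.

\begin{theorem}\label{main}
Let $\gamma$ be a smooth metric on $S^3$ whose isometry group has dimension at least two, and let $\lambda\in\mathbb R$. Suppose
\begin{equation}\label{adm}
R_\gamma>\max\{0,2\lambda\}.
\end{equation}
Then there is a smooth metric $g$ on the closed four-ball with $\Ric(g)=\lambda g$, $g^T=\gamma$ and $H>0$.
\end{theorem}

The principal case is that of torus invariant metrics, which depend on three functions of one variable. The two Killing fields need not be orthogonal.

One difficulty is that $\gamma$ controls only the combination $H^2-|A|^2$. Thus, along a sequence of solutions, the boundary might develop an edge while its intrinsic geometry remains bounded. The next theorem, which needs no symmetry, shows that compactness can fail only if $H$ becomes unbounded.

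\begin{theorem}\label{estimates}
Let $(\gamma_i,\lambda_i)$ converge smoothly to a pair satisfying (\ref{adm}), and let $g_i$ be solutions of (\ref{DP}) on the four-ball $M$, with these data and positive mean curvature.
\begin{enumerate}
\item There is a $C>0$ such that $|\Rm(g_i)|\leq C\, d_{g_i}(\cdot,\partial M)^{-2}$ for all $i$.
\item If the mean curvatures are uniformly bounded, a subsequence of $g_i$ converges smoothly up to the boundary, modulo diffeomorphisms which fix $\partial M$.
\end{enumerate}
\end{theorem}

We do not know how to bound $H$ for general $\gamma$, so the problem without symmetry remains open. We also make no claim of uniqueness.

The plan is as follows. In Section \ref{sec_est} we use the Chern--Gauss--Bonnet formula, whose cubic boundary term is bounded on the side we need, and maximum principles for functions of two points, which do not require an upper bound on $A$. These give the first part of Theorem \ref{estimates}. The second part is proven in Section \ref{sec_comp}, by blowing up at two different scales. In Section \ref{sec_deg} we show that under (\ref{adm}) the problem (\ref{DP}) is equivalent to an elliptic one, and count its solutions modulo two. Finally, in Section \ref{sec_sym} we bound $H$ for symmetric data and deduce Theorem \ref{main}.

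\section{Preliminary definitions.}
From now on $M$ is the closed unit ball in $\mathbb R^4=\mathbb C^2$ and $\Sigma=\partial M$. We write $\Diff$ for the group of diffeomorphisms of $M$ which are the identity on $\Sigma$. Given a metric $g$, let $\nu$ be the outward unit normal, $A=\nabla\nu$ and $H=\tr A$. We denote by $d$ the length metric of $(M,g)$, by $B(x,r)$ its balls, by $d_\gamma$ the distance of $(\Sigma,\gamma)$, and we set $y=d(\cdot,\Sigma)$. Shortest paths for $d$ may touch $\Sigma$.

\begin{definition}
A pair $(\gamma,\lambda)$ is admissible if it satisfies (\ref{adm}). A filling of $(\gamma,\lambda)$ is a solution of (\ref{DP}), smooth up to $\Sigma$, with $H>0$.
\end{definition}

For a filling, the contracted Gauss and Codazzi equations read
\begin{equation}\label{constraints}
\sigma_2(A):=\tfrac12\left(H^2-|A|^2\right)=\sigma,\qquad \dv_\gamma F=0,
\end{equation}
where $\sigma=\frac12R_\gamma-\lambda>0$ and $F=H\gamma-A$. It follows that
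\begin{equation}\label{algebra}
|A|<H,\qquad H^2\geq3\sigma,\qquad F\geq\frac{\sigma}{H}\,\gamma,\qquad \det A\leq(\sigma/3)^{3/2}.
\end{equation}
For the third inequality use $H-|A|=2\sigma/(H+|A|)$. For the last, note that if $H$, $\sigma_2(A)$ and $\det A$ are all positive then $A>0$, and the arithmetic-geometric mean inequality applies.

\begin{convention}
We fix a set $\mathcal D$ of admissible pairs, compact in the smooth topology. Unless otherwise stated, $g$ is a filling of a pair in $\mathcal D$, and positive constants such as $c,C,L,r_0$ depend only on $\mathcal D$. In particular $H\geq c$. We also fix $\alpha\in(0,1)$.
\end{convention}

\section{A priori estimates.}\label{sec_est}

\subsection{Integral bounds.}
For any metric on $M$ inducing $\gamma$, the Chern--Gauss--Bonnet formula takes the form
\begin{equation}\label{CGB}
8\pi^2=\frac14\int_M\left(|\Rm|^2-4|\Ric|^2+R^2\right)-2\int_\Sigma\left(\langle E_\gamma,A\rangle+\det A\right),
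\end{equation}
where $E_\gamma=\Ric_\gamma-\frac12R_\gamma\gamma$. The bound on total mean curvature below follows Miao and Wang \cite{MW}.

\begin{lemma}\label{integral}
We have $\Delta y\leq-c$ in the barrier sense, $y\leq C$, and
$$\int_\Sigma H+\int_M|\Rm|^2\leq C.$$
\end{lemma}
\begin{proof}
Along an inward normal geodesic, up to the first focal point, the mean curvature $h$ of the parallel hypersurfaces satisfies $h'\geq h^2/3+\lambda$. Initially $h^2/3+\lambda\geq R_\gamma/2\geq c$. Hence $h$ increases and blows up within bounded time, which gives the first two claims.

If $u$ is harmonic on $M$, Reilly's formula \cite{Re} and $\int_M|\nabla u|^2=\int_\Sigma uu_\nu$ give
$$\int_\Sigma A(\nabla^\gamma u,\nabla^\gamma u)\leq-\int_\Sigma\left(Hu_\nu^2+u_\nu(2\Delta_\gamma u+\lambda u)\right)\leq\int_\Sigma\frac{(2\Delta_\gamma u+\lambda u)^2}{4H}.$$
Take as boundary values the components of a Nash embedding of a metric $\gamma'$ with $|\gamma'-\gamma|_\gamma\leq\frac12$. Finitely many $\gamma'$ suffice for all of $\mathcal D$. Summing, we get $\int_\Sigma\langle A,\gamma'\rangle\leq C$, and $\langle A,\gamma'\rangle\geq H/2$ by (\ref{algebra}). Since $4|\Ric|^2=R^2$, the curvature bound follows from (\ref{CGB}) and (\ref{algebra}).
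\end{proof}

\subsection{Two-point estimates.}
The arguments here are in the spirit of Huisken \cite{Hu} and of Andrews and Clutterbuck \cite{AC}. We first record the second variation they use.

\begin{lemma}\label{variation}
Let $\eta:[0,\ell]\to M$ be a unit speed shortest path from $x$ to $q\in\Sigma$, with $\ell>0$, which meets $\Sigma$ at most at its endpoints. Suppose
\begin{equation}\label{slope}
d(x,q')\geq\ell-\tfrac14d_\gamma(q,q')\quad\textrm{for all $q'\in\Sigma$ near $q$.}
\end{equation}
If $x\in\Sigma$, assume the same with $x$ and $q$ interchanged. Let $e_1,e_2,e_3$ be parallel orthonormal fields normal to $\eta$, and $\theta$ the angle between $\dot\eta(\ell)$ and $\nu$.
\begin{enumerate}
\item We have $\cos\theta\geq\frac12$. The projections $V_j$ of $e_j(\ell)$ to $T_q\Sigma$ along $\dot\eta(\ell)$ satisfy $|V_j|\leq2$ and $\cos\theta\sum_jA(V_j,V_j)\geq H(q)/2$.
\item Move $q$ along the $\gamma$-geodesic with velocity $V_j$. Move $x$ in the same way if $x\in\Sigma$, and along the geodesic with velocity $e_j(0)$ otherwise. The moving points are joined by curves in $M$ whose lengths $\ell_j(t)$ are smooth, with $\ell_j(0)=\ell$ and
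$$\sum_j\ell_j''(0)\leq|\lambda|\ell-\tfrac12H(q).$$
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\dot\eta(\ell)=\sin\theta\,e+\cos\theta\,\nu$ with $e$ a unit tangent vector, and let $q_t=\exp^\gamma_q(-t\sin\theta\,e)$. Passing through $\eta(\ell-t)$ shows that $d(x,q_t)\leq\ell-t(1-\cos\theta)+o(t)$. So (\ref{slope}) gives $\tan(\theta/2)\leq\frac14$, that is, $\cos\theta\geq\frac{15}{17}$ and $\tan\theta\leq\frac8{15}$. Now
$$\sum_jA(V_j,V_j)=H+\tan^2\theta\,A(e,e)\geq(1-\tan^2\theta)H,$$
which proves (1). For (2), choose a variation with the given endpoints whose normal component is $e_j$. It stays in $M$ by transversality. In the sum of the second variations the interior contributes $-\lambda\ell$, and each endpoint on $\Sigma$ contributes its value of $-\cos\theta\sum_jA(V_j,V_j)$.
\end{proof}

\begin{lemma}\label{chord}
There is an $L\geq1$ such that $d_\gamma\leq Ld$ on $\Sigma\times\Sigma$.
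\end{lemma}
\begin{proof}
Let $f$ be a coordinate function of $\mathbb R^4$ restricted to $\Sigma$. It suffices to bound its Lipschitz constant $\Lambda$ with respect to $d$, and we may assume $\Lambda>4\sup|\nabla^\gamma f|$. As $d/d_\gamma\to1$ at the diagonal, the pairs with $f(p)-f(q)=\Lambda d(p,q)>0$ form a nonempty compact set away from the diagonal. Any two points of $\Sigma$ on a shortest path joining such a pair form another such pair. So these points are finite in number, and we may choose $p,q$ joined by a shortest path which meets $\Sigma$ only at its ends.

Condition (\ref{slope}) holds at both ends. Along the variations of Lemma \ref{variation}, the functions $\Lambda\ell_j(t)-f(p_j(t))+f(q_j(t))$ are minimal at $t=0$. Therefore $\Lambda H(q)/2\leq|\lambda|\Lambda\ell+C$. Since $\Lambda\ell\leq2$ and $H\geq c$, we obtain $\Lambda\leq C$.
\end{proof}

The next lemma replaces the usual construction of barriers, which would require a bound on $A$.

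\begin{lemma}\label{barrier}
There are $r_0,C_0>0$ with the following property. Let $p\in\Sigma$, $r\leq r_0$, and let $f$ be smooth on $B=B(p,r)$. Suppose that $|f|\leq1$ and $\Delta f\geq-r^{-2}$ in $B$, and that $r|\nabla^\gamma f|+r^2|(\nabla^\gamma)^2f|\leq1$ on $B\cap\Sigma$. Then
$$f(x)\leq f(p)+C_0\,d(x,p)/r\quad\textrm{for all $x\in B$.}$$
In particular, $\partial_\nu f(p)\geq-C_0/r$.
\end{lemma}
\begin{proof}
Take $r_0$ below half the injectivity radius of $\gamma$, with $|\lambda|r_0^2\leq1$. After rescaling we have $r=1$ and $|\lambda|\leq1$. Set
$$\delta=\frac1{4L},\qquad\varphi=f|_\Sigma+32\,d_\gamma(p,\cdot)^2,\qquad\omega(t)=\Lambda(t-t^2),$$
with $\Lambda$ a large constant. Note that $\Lambda/2\leq\omega'\leq\Lambda$ on $[0,\delta]$. We claim that
$$\Theta(x,q)=f(x)-\varphi(q)-\omega(d(x,q))\leq0$$
for all $(x,q)\in M\times\Sigma$ with $d_\gamma(p,q)\leq\frac12$ and $d(x,q)\leq\delta$. Taking $q=p$ then proves the lemma, since the case $d(x,p)>\delta$ follows from $|f|\leq1$.

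Suppose $\Theta$ has a positive maximum at $(x,q)$. Then $d_\gamma(p,q)<\frac14$ and, for large $\Lambda$, $\ell=d(x,q)<\delta$. If $x\in\Sigma$, Lemma \ref{chord} gives $f(x)-f(q)\leq L\ell\leq\omega(\ell)$. So $x$ is an interior point. If a shortest path from $x$ to $q$ met $\Sigma$ at $q'\neq q$, then $d_\gamma(q,q')\leq\frac14$ and
$$\Theta(x,q')-\Theta(x,q)\geq(\Lambda/2-CL)\,d(q,q')>0,$$
which is impossible. Maximality also gives (\ref{slope}) for large $\Lambda$.

Differentiate twice along the three variations of Lemma \ref{variation}, and along the variation which fixes $q$ and slides $x$ along the geodesic. Since $\omega''<0$, the terms $-\omega''(\ell_j')^2$ may be dropped, and we find
$$0\geq\Delta f(x)-C-\omega'(\ell)|\lambda|\ell-\omega''\geq\Lambda-C-1.$$
This is a contradiction for large $\Lambda$.
\end{proof}

\subsection{Interior curvature bounds.}
We rule out collapse by an Alexandrov--Bakelman--Pucci argument, of the kind used on manifolds by Cabr\'e in \cite{Ca}.

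\begin{lemma}\label{volume}
For every interior point $x$ we have $\vol B(x,y(x))\geq c\,y(x)^4$.
\end{lemma}
\begin{proof}
Write $y=y(x)$, let $p\in\Sigma$ be closest to $x$, and put $r=\min\{y,r_0\}\geq cy$ and $\epsilon=1/(4L)$. For $z\in\Sigma$ with $d_\gamma(z,p)\leq\epsilon r$, define
$$\varphi_z=\frac{\epsilon}{2r}\min\{d_\gamma(\cdot,z),r\}^2.$$
Let $q$ minimize $d(x,\cdot)+\varphi_z$ on $\Sigma$, and let $\eta:[0,\ell]\to M$ be a shortest path from $x$ to $q$. Comparison with $p$ gives $d_\gamma(q,z)\leq\epsilon r$ and $y\leq\ell\leq2y$. By Lemma \ref{chord}, $\varphi_z$ is $\frac14$-Lipschitz for $d$. Hence $\eta$ meets $\Sigma$ only at $q$, and (\ref{slope}) holds. The first variation yields
\begin{equation}\label{Z}
z=\exp_q^\gamma\left(\epsilon^{-1}r\,\dot\eta(\ell)^T\right).
\end{equation}
The right side defines a smooth map $Z$ on the open set of unit vectors at $x$ whose geodesics first meet $\Sigma$ transversally. Let $\mathcal C$ be the compact set of all initial vectors $\dot\eta(0)$ obtained as $z$ varies. Then $\vol_\gamma Z(\mathcal C)\geq cr^3$.

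The point $q$ is not conjugate to $x$. Indeed, a Jacobi field vanishing at both ends would be a null vector of the nonnegative second variation of length plus $\varphi_z$. As the endpoint is free on $\Sigma$, its derivative at $q$ would vanish too. Thus the distance from $x$ has a smooth branch $\hat d$ near $q$, and $S=(\nabla^\gamma)^2(\hat d+\varphi_z)$ is nonnegative at $q$. By Lemma \ref{variation} and Laplacian comparison,
$$\sum_jS(V_j,V_j)\leq\Delta\hat d-\cos\theta\sum_jA(V_j,V_j)+C/r\leq C/r.$$
So $|(\nabla^\gamma)^2\hat d|\leq C/r$ at $q$. Since $\dot\eta(\ell)^T=\nabla^\gamma\hat d$, it follows from (\ref{Z}) that the Jacobian of $Z$ on $\mathcal C$ is at most $CJ(\ell)$, where $J$ is the volume density in polar coordinates at $x$. Bishop's inequality gives $J(\ell)\leq CJ(t)$ for $t\in[y/2,y]$. Hence $\int_{\mathcal C}J(t)\geq cr^3$ for these $t$, and we integrate in $t$.
\end{proof}

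The topological step in the following proof is as in Chang and Ge \cite{CG}.

\begin{proof}[Proof of Theorem \ref{estimates}, part (1)]
Suppose $\max y^2|\Rm|\to\infty$ along a sequence of fillings, and rescale so that $|\Rm|=1$ at the maximum points. By Lemmata \ref{integral} and \ref{volume} and volume comparison, a subsequence converges smoothly to a complete, nonflat, Ricci flat manifold with Euclidean volume growth and $\int|\Rm|^2<\infty$. By \cite{BKN} and the splitting theorem, it has one end, asymptotic to $\mathbb R^4/\Gamma$. The group $\Gamma$ is nontrivial, by rigidity in Bishop's inequality.

A large compact core $Y$, with $\partial Y=S^3/\Gamma$, embeds in $M\subset S^4$. By the Mayer--Vietoris sequence $Y$ is a rational homology ball, so its Euler characteristic is $\chi=1$ and its signature is $\tau=0$. By Crisp and Hillman \cite{CH}, a nontrivial space form $S^3/\Gamma$ can embed in $S^4$ only if $\Gamma$ is the quaternion group or the binary icosahedral group.

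Every Ricci flat space asymptotic to $\mathbb R^4/\Gamma$ satisfies
$$2\left(\chi-1/|\Gamma|\right)\geq3\,|\tau-\eta_\Gamma|,$$
where $\eta_\Gamma$ is the eta invariant of $S^3/\Gamma$, up to sign \cite{Na}. For $Y$ this gives $3|\eta_\Gamma|<2$. On the other hand, for these two groups Kronheimer's spaces \cite{Kr} have $|\tau|=k$ and $\chi=k+1$, with $k=4$ and $k=8$. For them the inequality gives $3|\eta_\Gamma|>k-2\geq2$, a contradiction.
\end{proof}

\section{A compactness theorem.}\label{sec_comp}
In this section we assume $H\leq H_0$, and constants may depend on $H_0$. By (\ref{algebra}), $A$ is bounded and $F$ is uniformly positive definite.

We use the following from \cite{AKKLT}. Bounds on the Ricci curvatures of $M$ and $\Sigma$ and on the Lipschitz norm of $H$, together with lower bounds on the injectivity radii of $M$, of $\Sigma$ and of the normal exponential map, give boundary harmonic charts of uniform size in which $g$ is bounded in $C^{1,\alpha}$. In these charts the components of an Einstein metric solve Dirichlet and Neumann problems with data determined by $\gamma$ and $H$. In particular, if $\gamma$ is smoothly controlled, a $C^{k,\alpha}$ bound on $H$ gives a $C^{k+1,\alpha}$ bound on $g$.

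We combine this with two first order elliptic systems. Take an orthonormal frame $e_0,\ldots,e_3$, obtained algebraically from a boundary chart, with $e_0=\nu$ on $\Sigma$. Let $\omega$ and $\Omega^{ab}$ be its connection and curvature forms. Since $g$ is Einstein, $\Omega^{0k}=\pm\ast\Omega^{ij}$ when $\{i,j,k\}=\{1,2,3\}$. Writing $\star$ for contractions, the Bianchi and Gauss equations give
\begin{equation}\label{bianchi}
d\Omega^{ij}=\omega\star\Omega,\qquad d^*\Omega^{ij}=\omega\star\Omega,\qquad(\Omega^{ij})^T=\Omega^{ij}_\gamma+A\star A.
\end{equation}
This is the Hodge system with prescribed tangential part, for which local $W^{1,p}$ and Schauder estimates hold, see \cite{Sch}. By freezing coefficients, a $C^1$ bound on $g$ suffices for the former.

Next, in coordinates on $\Sigma$ let $\beta_k=A_{kj}dx^j$. The Codazzi equation and the derivative of $\sigma_2(A)=\sigma$ give
\begin{equation}\label{codazzi}
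\begin{aligned}
d\beta_k&=\Rm\star\nu+\partial\gamma\star A,\\
F^{ij}\partial_i(\beta_k)_j&=\partial_k\sigma+F\star(\Rm\star\nu+\partial\gamma\star A).
\end{aligned}
\end{equation}
After subtracting a primitive of the first right side, $\beta_k$ is the differential of a solution of a scalar elliptic equation. Hence local $C^{k,\alpha}$ bounds on $A$ and on the right sides give $C^{k+1,\alpha}$ bounds on $A$.

We also need a collar of uniform width. This use of mean convexity appears in Liu \cite{Liu}.

\begin{lemma}\label{collar}
The injectivity radius $i_b$ of the normal exponential map of $\Sigma$ equals the distance to its nearest focal point.
\end{lemma}
\begin{proof}
Otherwise two normal geodesics of length $i_b$, free of focal points, meet at a point $z$. They define smooth branches $y_1,y_2$ of the distance from $\Sigma$, and no point near $z$ has both $y_1<i_b$ and $y_2<i_b$. Hence $\nabla y_1=-\nabla y_2$ at $z$. There the Hessian of $y_1+y_2$ annihilates $\nabla y_1$ and has negative trace, by the proof of Lemma \ref{integral}. So $y_1+y_2<2i_b$ somewhere on the hypersurface $\{y_1=y_2\}$ near $z$, a contradiction.
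\end{proof}

\begin{proof}[Proof of Theorem \ref{estimates}, part (2)]
We first show that
$$P=\sup_M|\Rm|+\sup_\Sigma|\nabla^\gamma A|$$
is bounded. Suppose $P\to\infty$ along a sequence, whose index we omit.

Consider the metrics $Pg$, pointed at arbitrary points of $\Sigma$. They satisfy $|\Rm|\leq1$, $|\nabla^\gamma A|\leq1$ and $|A|\to0$, and their boundaries converge intrinsically to $\mathbb R^3$. The injectivity radii are bounded below by Lemmata \ref{volume} and \ref{collar} and \cite{CGT}. So a subsequence converges in $C^{1,\alpha'}$ for $\alpha'<\alpha$, and smoothly in the interior. The right sides in (\ref{bianchi}) are bounded and the boundary data are uniformly Lipschitz. Thus the curvature of $Pg$ is locally bounded in $W^{1,p}$ for every $p$, and so in $C^\alpha$, up to the boundary.

The limit is Ricci flat, with flat and totally geodesic boundary, and is therefore smooth up to the boundary. Write it as $dt^2+g_t$ in a collar. The Einstein equation expresses $\partial_t^2g_t$ through $\Ric(g_t)$ and terms quadratic in $\partial_tg_t$, so all $t$-derivatives of $g_t$ vanish at $t=0$. We may then attach a flat half space and obtain a smooth Ricci flat metric. It is real analytic, so the limit is flat.

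By the $C^\alpha$ bound, the curvature of $Pg$ tends to zero uniformly at bounded distance from $\Sigma$. Part (1) of the theorem controls it at large distance. We conclude that
$$\sup_M|\Rm(g)|=o(P).$$

Hence there are points of $\Sigma$ where $|\nabla^\gamma A|\geq P/2$. At these points we blow up again, setting $\tilde\gamma=P^2\gamma$ and $\tilde A=P^2A$. The eigenvalues of $\tilde A$ with respect to $\tilde\gamma$ are the original principal curvatures. So $\tilde A$ is bounded, $\sigma_2(\tilde A)=\sigma$ and $|\tilde\nabla\tilde A|\leq1$. In the rescaled form of (\ref{codazzi}) the curvature enters as $P^{-1}\Rm(g)$. This tends to zero, and is bounded in $C^\alpha$ at length scale $P^{-1/2}$, hence also at the smaller scale $P^{-1}$.

Therefore a subsequence of $\tilde A$ converges in $C^1_{loc}$ to a bounded Codazzi tensor $D^2u$ on $\mathbb R^3$ with $|D^3u(0)|\geq\frac12$. Here $\Delta u>0$ and $\sigma_2(D^2u)$ is a positive constant. The operator $\sigma_2^{1/2}$ is concave on this cone, and uniformly elliptic along $u$. The Evans--Krylov estimate \cite[Theorem 17.14]{GT} on balls of radius $\rho\to\infty$ shows that $D^2u$ is constant. This contradiction proves that $P\leq C$.

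We now have uniform charts at unit scale, and (\ref{bianchi}) and (\ref{codazzi}) bound $A$ in $C^{1,\alpha}$. If $A$ is bounded in $C^{k,\alpha}$, $k\geq1$, then $g$ is bounded in $C^{k+1,\alpha}$. Then (\ref{bianchi}) bounds $\Rm$ in $C^{k,\alpha}$, and (\ref{codazzi}) bounds $A$ in $C^{k+1,\alpha}$. As the diameter is bounded, a subsequence converges smoothly modulo diffeomorphisms. Their restrictions to $\Sigma$ subconverge, because $\gamma_i$ converges, so they can be corrected to lie in $\Diff$.
\end{proof}

\section{A continuation principle.}\label{sec_deg}

\subsection{An equivalent elliptic problem.}
Let $g_0$ be a filling of $(\gamma_0,\lambda_0)$. For $g$ near $g_0$ in $C^{k,\alpha}$, with $k$ large, and $\lambda$ near $\lambda_0$, set
$$\beta(g)=-\dv_{g_0}g+\tfrac12d\tr_{g_0}g,\qquad\Phi(g)=\Ric(g)-\lambda g+\delta_g^*\beta(g),$$
where $\delta^*_g$ is the symmetrized covariant derivative. We use four facts from \cite[Lemma 2.9, Corollary 2.3, Proposition 2.5 and Section 3]{An08}.
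\begin{enumerate}
\item[(a)] Each $g$ near $g_0$ is carried into the slice $\{\beta=0\}$ by a unique element of $\Diff$ near the identity.
\item[(b)] If $\Phi(g)=0$ and $\beta(g)|_\Sigma=0$, then $\beta(g)=0$ and $\Ric(g)=\lambda g$. The linearized statement also holds.
\item[(c)] Since $\pi_1(M,\Sigma)=0$, the map $h\mapsto(D\Phi(h),\beta(h)|_\Sigma)$ is onto.
\item[(d)] With the additional boundary operators given by the trace free part of $h^T$ and by $H'(h)$, this map is elliptic of index zero.
\end{enumerate}
The first two rest on the invertibility of $\nabla^*\nabla-\lambda$ on vector fields vanishing on $\Sigma$, which is an open condition in $(g,\lambda)$. For a filling with $\lambda>0$ it follows from Kato's inequality and Reilly's lower bound $4\lambda/3$ for the first Dirichlet eigenvalue \cite{Re}.

Define $u>0$ on $\Sigma$ by $u^4=\frac13\tr_\gamma g^T$, and put
$$\mathcal F(g,\gamma,\lambda)=\left(\Phi(g),\ \beta(g)|_\Sigma,\ g^T-u^4\gamma,\ 2u^5(\sigma_2(A)+\lambda)-R_\gamma\right).$$
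The third entry is trace free for $\gamma$. We identify these bundles for nearby $\gamma$ by projection.

\begin{lemma}\label{elliptic}
Near $(g_0,\gamma_0,\lambda_0)$, for smooth $\gamma$, the zeros of $\mathcal F$ are exactly the fillings which lie in the slice. At this point $D_g\mathcal F$ is elliptic of index zero, and its cokernel is spanned by derivatives of $\mathcal F$ along smooth variations of $\gamma$.
\end{lemma}
\begin{proof}
If $\mathcal F=0$, then $g$ is Einstein by (b), and the Gauss equation shows that $g^T=u^4\gamma$ has scalar curvature $u^{-5}R_\gamma$. This means $(-8\Delta_\gamma+R_\gamma)(u-1)=0$, so $u=1$, since $R_\gamma>0$. The converse is clear, and smoothness of $g$ will follow from ellipticity.

The principal part of the last boundary operator is $2F^{ij}A'_{ij}(h)$. To check the Lopatinskii condition, let $h=\hat he^{i\xi\cdot x-|\xi|t}$, $\xi\neq0$, satisfy the homogeneous boundary conditions on the flat half space $t\geq0$. Then $\beta(h)$ vanishes identically, so $h$ solves the linearized Einstein equation. We have $h^T=\varphi\delta$, and the linearized Gauss equation gives $|\xi|^2\varphi=0$. Now $\beta(h)=0$ gives $h_{0j}=-i\xi_jh_{00}/(2|\xi|)$, whence
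$$A'_{ij}(h)=\pm\frac{\xi_i\xi_j}{2|\xi|}h_{00}.$$
Since $F(\xi,\xi)>0$, we get $h=0$. This argument works for any positive definite $F$. Deforming $F$ linearly to $\gamma$ and using (d), we see that the index is zero.

A variation $\dot\gamma$ changes only the last two entries of $\mathcal F$. The third changes by minus the trace free part of $\dot\gamma$. If $\dot\gamma=4\varphi\gamma$, the fourth changes by $(8\Delta_\gamma-R_\gamma)\varphi$. So all smooth values of these two entries are attained, and (c) proves the last claim.
\end{proof}

\begin{lemma}\label{round}
Let $\gamma$ be the unit round metric and $\lambda=0$. Up to $\Diff$, the only filling is the Euclidean ball, and there $D_g\mathcal F$ is invertible.
\end{lemma}
\begin{proof}
Here $E_\gamma=-\gamma$ and $\vol\Sigma=2\pi^2$, so (\ref{CGB}) becomes
\begin{equation}\label{CGBround}
\frac14\int_M\left(|\Rm|^2-4|\Ric|^2+R^2\right)+2\int_\Sigma(H-\det A-2)=0.
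\end{equation}
For a filling, (\ref{algebra}) gives $H\geq3$ and $\det A\leq1$. Hence $g$ is flat and $A=\gamma$. The developing map takes $\Sigma$ isometrically to a unit sphere. By the maximum principle it takes the interior into the open ball, so it is a covering, and thus an isometry.

Let $h\in\ker D_g\mathcal F$. Linearizing the proof of Lemma \ref{elliptic}, we get $\Ric'(h)=0$, $\beta(h)=0$ and $h^T=0$. By (\ref{constraints}) the variation $\dot A$ of the shape operator is trace free. Now apply (\ref{CGBround}) to $g+\epsilon h$. If $A=I+D$, then $H-\det A-2=-\sigma_2(D)-\det D$, so the terms of order $\epsilon^2$ give
$$\frac14\int_M|\Rm'(h)|^2+\int_\Sigma|\dot A|^2=0.$$
Therefore $h=\mathcal L_Wg$ for a vector field $W$, whose flow preserves both fundamental forms of $\Sigma$ to first order. After subtracting a Killing field, $W=0$ on $\Sigma$. As $\beta(h)=0$ means $\Delta W=0$, we get $h=0$. The index is zero, so $D_g\mathcal F$ is invertible.
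\end{proof}

\subsection{Counting solutions.}

\begin{theorem}\label{continuation}
Let $G\subset SO(4)$ be a compact connected group, and $(\gamma_t,\lambda_t)$, $t\in[0,1]$, a smooth path of $G$-invariant admissible pairs, with $\gamma_0$ the unit round metric and $\lambda_0=0$. Suppose that $H$ is uniformly bounded over all $G$-invariant fillings of these pairs. Then $(\gamma_1,\lambda_1)$ has a $G$-invariant filling.
\end{theorem}
\begin{proof}
An isometry which fixes $\Sigma$ is the identity. By Arzel\`a--Ascoli, it follows that $\Diff$ acts freely and properly, and by (a) a small slice at a filling $g_0$ meets each orbit at most once.

Suppose the action of $G$ on $\Sigma$ extends isometrically both to $g_0$ and to a nearby $g$ in the slice. Denote the two extensions of $\vartheta\in G$ by $\vartheta_0$ and $\vartheta_g$. The metric $\vartheta_0^*g=(\vartheta_g^{-1}\vartheta_0)^*g$ lies in the slice and in the orbit of $g$. So it equals $g$, and the two extended actions coincide.

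Let $Z$ be the set of pairs $(t,[g])$, where $[g]$ is the $\Diff$-orbit of an invariant filling of $(\gamma_t,\lambda_t)$. By Theorem \ref{estimates}, every sequence in $Z$ has a convergent subsequence, and the action of $G$ extends isometrically to the limit. By the previous paragraph this action is conjugate in $\Diff$ to the linear one. Hence $Z$ is compact. For the same reason, $Z$ is given locally by the $G$-invariant zeros of $\mathcal F$.

On invariant tensors $D_g\mathcal F$ still has index zero. Indeed, deforming $g$ and $F$ linearly connects its principal part, through equivariant elliptic problems, to that of the invertible operator of Lemma \ref{round}. By Lemma \ref{elliptic}, averaging and compactness, there are invariant tensors $\dot\gamma_1,\ldots,\dot\gamma_m$ whose variations span the invariant cokernel at every point of $Z$.

Consider the triples $(t,z,[g])$, where $z\in\mathbb R^m$ is small and $g$ is an invariant filling of $(\gamma_t+\sum z_j\dot\gamma_j,\lambda_t)$. By the implicit function theorem, near $Z$ they form a manifold of dimension $m+1$, with boundary at $t=0,1$. Its charts are finite dimensional smooth families of smooth metrics, so the changes of slice are smooth.

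Suppose there is no invariant filling at $t=1$. Choose a relatively compact neighbourhood $U$ of $Z$ in this manifold, whose closure avoids $t=1$. For small $z$, the fibre of $U$ over $z$ is compact. By Lemma \ref{round} it has exactly one point with $t=0$, where it is transverse to the boundary. Taking for $z$ a regular value, we obtain a compact one-manifold with a single boundary point, which is impossible.
\end{proof}

Marques in \cite{Ma} proves that the space of metrics of positive scalar curvature on $S^3$ is path connected. Thus any admissible pair can be reached by first deforming the metric, with $\lambda=0$, and then $\lambda$. Taking $G$ trivial we obtain the following.

\begin{corollary}
If $H$ is bounded on the fillings of each compact set of admissible pairs, then every admissible pair has a filling.
\end{corollary}

\section{Estimates for symmetric metrics.}\label{sec_sym}

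\begin{theorem}\label{Hbound}
Let $G\subset SO(4)$ be the standard $T^2$, $SO(3)$ or $SU(2)$. Every $G$-invariant filling of a pair in $\mathcal D$ satisfies $H\leq C$.
\end{theorem}

Until the end of the proof we consider $G=T^2$.

\subsection{The Killing fields.}
Let $K_1,K_2$ generate the rotations of $z_1,z_2$. Write their Gram matrix $\mathcal G$ as the quadratic form
$$|t_1K_1+t_2K_2|^2=X^2(t_1+vt_2)^2+N^2t_2^2.$$
Here $X^2=|K_1|^2$ is $|z_1|^2$ times a smooth positive function, and $g(K_1,K_2)$ is smoothly divisible by $|z_1|^2|z_2|^2$. Hence $v$ is smooth on $M$ and vanishes on $\{z_2=0\}$, and $N$ is smooth and positive away from this disc.

We recall the standard reduction of the Einstein equation, see \cite[Section 7.1]{Wa} and \cite{KL}. Since $\Ric(K_a)=\lambda K_a$, the functions $\ast(K_1\wedge K_2\wedge dK_a)$ are constant, and they vanish at the origin. So the distribution orthogonal to the orbits is integrable, and the components of the Einstein equation along the orbits are $\dv(\mathcal G^{-1}\nabla\mathcal G)=-2\lambda I$. In particular, on the regular orbits,
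\begin{equation}\label{reduced}
\Delta\log(XN)=-2\lambda,\qquad\dv(X^2N^{-2}\nabla v)=0.
\end{equation}
Any Killing field $K$ satisfies $\frac12\Delta|K|^2=|\nabla K|^2-\lambda|K|^2$ and $2|\nabla|K||^2\leq|\nabla K|^2$. Together with (\ref{reduced}), this gives
\begin{equation}\label{subsuper}
\Delta\log|K|\geq-\lambda\geq\Delta\log N,
\end{equation}
each inequality holding wherever the logarithm is defined.

Let $S\subset\Sigma$ be the circle $\{z_1=0\}$.

\begin{lemma}\label{killing}
The following estimates hold.
\begin{enumerate}
\item $|K_1|+|K_2|+|v|\leq C$ on $M$.
\item $A(K,K)\geq-C(t_1^2+t_2^2)$ on $\Sigma$, for $K=t_1K_1+t_2K_2$.
\item $X\leq Cd(\cdot,S)$ on $M$.
\item There is an $r_1>0$ such that $N\geq c$ where $d(\cdot,S)\leq r_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (\ref{subsuper}) and Lemma \ref{integral}, $\log|K_a|-Cy$ has no interior maximum, and $y\leq C$. This bounds $|K_a|$. For $T>\sup_\Sigma|v|$, the functions $(\pm v-T)_+$ are supported away from $\Sigma$ and $\{z_2=0\}$. Testing (\ref{reduced}) with them gives $|v|\leq T$, and (1) follows. For (2), apply Lemma \ref{barrier} with $r=r_0$ to a small multiple of $|K|^2$, and use $\partial_\nu|K|^2=2A(K,K)$.

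For (3), fix $p\in S$ and set $m(r)=\sup_{B(p,r)}X$. By Lemma \ref{chord}, $X\leq C_1r$ on $B(p,r)\cap\Sigma$. Choose $\epsilon<1/e$ so small that
$$e^2\epsilon\leq\mu:=\frac1{C_0\log(1/\epsilon)}<1.$$
Let $\zeta$ be a smooth convex function, zero on $(-\infty,0]$, with $0\leq\zeta'\leq1$ and $\zeta(t)\geq t-1$. If $r\leq r_0$ and $\epsilon m(r)>C_1r$, the function
$$f=\frac1{\log(1/\epsilon)}\,\zeta\left(\log\frac X{\epsilon m(r)}\right)$$
is smooth on $B(p,r)$ and vanishes on $B(p,r)\cap\Sigma$. It satisfies $0\leq f\leq1$ and $\Delta f\geq-|\lambda|$, by (\ref{subsuper}). Lemma \ref{barrier} then gives $X\leq e^2\epsilon m(r)$ on $B(p,\mu r)$. So for every $r\leq r_0$,
$$m(\mu r)\leq\max\{\mu\,m(r),\,C_1r/\epsilon\}.$$
Iterating from $r_0$ gives $m(r)\leq Cr$.

For (4), let $\iota(z_1,z_2)=(z_1,-z_2)$ and $p\in S$. By Lemma \ref{chord},
$$\pi|K_2|(x)\geq d(x,\iota x)\geq d(p,\iota p)-2d(x,p)\geq c-2d(x,p).$$
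Now use $N^2=|K_2|^2-v^2X^2$ with (1) and (3).
\end{proof}

\subsection{Controlling the mean curvature.}
Let $s=d_\gamma(\cdot,S)\in[0,s_*]$, and denote derivatives in $s$ by primes. Let $k$ be the second fundamental form of the tori $\{s=\mathrm{const}\}$ in $\Sigma$, and $\tau=\tr k$. By the integrability noted above, $A(\partial_s,K_a)=0$. So $A=\kappa\,ds^2+b$, with $b$ a form on the tori. Put
$$a=\tr b=F(\partial_s,\partial_s)>0.$$
The constraints (\ref{constraints}) give
\begin{equation}\label{ode}
\kappa a+\det b=\sigma,\qquad a'=\tau\kappa-\langle k,b\rangle.
\end{equation}
Since $H=\kappa+a$ and $\det b\leq a^2/4$, we have
\begin{equation}\label{Ha}
Ha=\sigma+a^2-\det b\geq\sigma.
\end{equation}
It is therefore enough to bound $|b|$ from above and $a$ from below. The logarithmic divergence used in the next lemma is the one behind Heinz's strict convexity estimate \cite{He}.

\begin{lemma}\label{middle}
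For every small $\delta>0$ we have $H\leq C(\delta)$ where $\delta\leq s\leq s_*-\delta$.
\end{lemma}
\begin{proof}
We work on $I=[\delta/2,s_*-\delta/2]$, with constants depending on $\delta$. Lemma \ref{integral} gives $\int_IH\,ds\leq C$. As $a+|a'|\leq CH$, it follows that $a\leq C$. By Lemma \ref{killing}(2) we have $b\geq-C$, so $|b|\leq C$. Thus $0<Ha\leq C$ and, by (\ref{ode}),
$$aa'=\tau Ha+O(a).$$
Given $s_0\in[\delta,s_*-\delta]$, move away from $s_0$ in a direction in which $\tau(s_0)(s-s_0)\leq0$, and let $t=|s-s_0|\leq\delta/2$. Since $\tau$ is Lipschitz, $\frac d{dt}a^2\leq C(t+a)$. So $\sqrt{a^2+t^2}$ has derivative at most $C$, and $a\leq a(s_0)+Ct$. By (\ref{Ha}),
$$C\geq\int_IH\,ds\geq\int_0^{\delta/2}\frac{c\,dt}{a(s_0)+Ct}.$$
This forces $a(s_0)\geq c$, and then $H(s_0)\leq C$.
\end{proof}

\begin{lemma}\label{axis}
There is a $\delta>0$ such that $H\leq C$ where $s\leq\delta$.
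\end{lemma}
\begin{proof}
In the orthonormal frame $K_1/X$, $(K_2-vK_1)/N$, the form $b$ has entries
$$b_{11}=\partial_\nu\log X,\qquad b_{22}=\partial_\nu\log N,\qquad b_{12}=\frac X{2N}\partial_\nu v.$$
The same formulas hold for $k$, with $\partial_s$ in place of $\partial_\nu$. Smoothness of $\gamma$ gives
$$X=s+O(s^3),\qquad\tau=s^{-1}+O(s),\qquad|k_{22}|+|k_{12}|=O(s).$$
Set $Q=\sigma+b_{12}^2+b_{22}^2$. The first equation in (\ref{ode}) says $a(\kappa-b_{11})=Q-a^2$, and the second then becomes
$$aa'=\tau(Q-a^2)+a\left(k_{22}(b_{11}-b_{22})-2k_{12}b_{12}\right).$$
The last term is $O(s)(a^2+Q)$. Hence, for $\delta$ small, $w=s^2a^2$ satisfies
\begin{equation}\label{w}
sQ-Cw\leq w'\leq3sQ+Cw\quad\textrm{on $(0,\delta]$},\qquad w(0)=0.
\end{equation}
We also require $(L+1)\delta\leq\min\{r_0,r_1\}$. Since $Q\geq\sigma$, the first inequality gives $a\geq c$. It also gives $w(s)\leq Cw(\delta)$, so by Lemma \ref{middle}
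\begin{equation}\label{rough}
a\leq C/s.
\end{equation}

We now bound $Q$ at a point $q\in\Sigma$ with $0<s=s(q)\leq\delta$. Lemma \ref{killing}(2), applied to $K_2-v(q)K_1$, gives $b_{22}\geq-C$. By (\ref{subsuper}) and Lemma \ref{killing}, we may apply Lemma \ref{barrier} on $B(q,\delta)$ to a small multiple of $-\log N$. This gives $b_{22}\leq C$.

To bound $b_{12}$, take $t=-v(q)\pm1$ and consider
$$f=\log\frac{|K_2+tK_1|^2}{N^2}=\log\left(1+\frac{(v+t)^2X^2}{N^2}\right).$$
It is subharmonic on $B(q,s)$ by (\ref{subsuper}), and $0\leq f\leq Cs^2$ there by Lemma \ref{killing}. Its restriction to $\Sigma$ is determined by $\gamma$, is bounded in $C^2$, and vanishes along $S$ together with its gradient. By Lemma \ref{chord}, $|\nabla^\gamma f|\leq Cs$ on $B(q,s)\cap\Sigma$. So Lemma \ref{barrier} applies to $f/(Cs^2)$ with $r=s$, and at $q$ we get
$$-Cs\leq\partial_\nu f=\frac{2X^2}{N^2+X^2}\left(\pm\partial_\nu v+b_{11}-b_{22}\right).$$
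By (\ref{rough}), $b_{11}-b_{22}=a-2b_{22}\leq C/s$. Using both signs we obtain $|\partial_\nu v|\leq C/s$, that is, $|b_{12}|\leq C$.

Thus $Q\leq C$, and the second inequality in (\ref{w}) gives $a\leq C$. So $|b|\leq C$, and (\ref{Ha}) bounds $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Hbound}]
For $G=T^2$, combine Lemma \ref{axis}, its counterpart with $z_1$ and $z_2$ interchanged, and Lemma \ref{middle}.

For $G=SO(3)$ we have $\gamma=ds^2+\rho(s)^2g_{S^2}$. Equations (\ref{ode}) and (\ref{Ha}) hold with spheres in place of tori, and $b$ is pure trace. So the proof of Lemma \ref{middle} applies, without Lemma \ref{killing}. Moreover (\ref{ode}) gives $(\rho^3a^2)'=4\sigma\rho^2\rho'$. Hence $c\leq a\leq C$ near the two poles, and (\ref{Ha}) bounds $H$ there.

For $G=SU(2)$ the mean curvature is constant, and Lemma \ref{integral} bounds it.
\end{proof}

\subsection{Existence.}

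\begin{proof}[Proof of Theorem \ref{main}]
The isometry group of $\gamma$ contains a subgroup $G$ isomorphic to $T^2$, $SO(3)$ or $SU(2)$. Its principal orbits have dimension at least two, and its action is conjugate to the standard one, see \cite{Ne}. Every diffeomorphism of $S^3$ extends over the ball \cite{Ce}, so we are free to pull back $\gamma$. By Theorems \ref{continuation} and \ref{Hbound}, it suffices to join $\gamma$ to the round metric through invariant metrics of positive scalar curvature. Indeed, we can follow such a path with $\lambda=0$, and then deform $\lambda$ linearly.

If $G=SO(3)$, then $\gamma=u^4\gamma_0$ after an equivariant diffeomorphism, with $\gamma_0$ round. Positivity of the scalar curvature is a convex condition on $u$.

If $G=SU(2)$, then $\gamma$ is diagonal in a standard invariant frame, with entries $x_1^2,x_2^2,x_3^2$. Its scalar curvature is a positive multiple of $2\sum_{i<j}x_i^2x_j^2-\sum_ix_i^4$. This is positive exactly when $x_1,x_2,x_3$ satisfy the strict triangle inequalities, again a convex condition.

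If $G=T^2$, after an equivariant diffeomorphism and a scaling we have
$$\gamma=ds^2+X^2(d\phi_1+v\,d\phi_2)^2+N^2d\phi_2^2,\qquad0\leq s\leq\pi/2.$$
With $l_1=\log X$ and $l_2=\log N$,
$$R_\gamma=-2(l_1''+l_2'')-2\left((l_1')^2+l_1'l_2'+(l_2')^2\right)-\frac{X^2(v')^2}{2N^2}.$$
Scaling $v$ to zero does not decrease $R_\gamma$. When $v=0$, $R_\gamma$ is concave in $(l_1,l_2)$, so we may interpolate linearly to $(\log\sin s,\log\cos s)$. Smoothness of the metric means that $l_1-\log\sin s$, $l_2-\log\cos s$ and $v$ extend to smooth even functions about both endpoints, with the first vanishing at $0$ and the other two at $\pi/2$. Both deformations preserve these conditions, and the proof is complete.
\end{proof}

\end{document}
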